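\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\def\ZZ{{\mathbb Z}}
\def\CC{{\mathbb C}}
\def\RR{{\mathbb R}}
\def\PP{{\mathbb P}}
\def\EE{{\mathbb E}}
\def\T{{\mathbb T}}
\def\V{{\mathcal V}}
\def\VV{{\mathsf V}}
\def\A{{\mathcal A}}
\def\B{{\mathcal B}}
\def\M{{\mathcal M}}
\def\LL{{\mathcal L}}
\def\X{{\mathcal X}}
\def\Tr{{\mathsf T}}
\def\ee{{\mathbf e}}
\def\om{\omega}
\def\id{{\rm id}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\mc}{mc}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\bt}{bot}

\title[Elliptic classes and vertex functions]{Elliptic classes and vertex functions on Langlands dual flag varieties}
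\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the elliptic classes of Schubert varieties in $G/P$ transform a generating series of rational curves in $G/P$ into the corresponding series for the Langlands dual group. This is 3d mirror symmetry of vertex functions, defined here by motivic Chern classes, for dual parabolic Slodowy varieties of every Lie type. It implies the duality theorem of Rim\'anyi and Weber. We also extend the duality of elliptic classes to all Kac--Moody flag varieties.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Elliptic classes and Langlands duality}
Let $G$ be a simply connected semisimple group. The elliptic class of a Schubert variety $X_\om\subset G/B$, constructed in \cite{RW19,KRW}, has a local component $E_\sigma(X_\om)$ at every torus fixed point $\sigma$. It is a function of equivariant variables $z$, dynamical variables $u$, and a parameter $h$. Rim\'anyi and Weber \cite{RW} proved that, after normalization and reindexing, the matrices of these functions for $G$ and for the Langlands dual group $G^\vee$ are transposes of each other, with $z$ and $u$ exchanged. Lenart, Zhao and Zhong \cite{LZZ} gave a version in which the two matrices are inverse to each other. In type A the duality was found in \cite{RSVZ} and extended to bow varieties in \cite{BR}.

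\subsection{3d mirror symmetry}
Aganagic and Okounkov \cite{AO} predict a stronger statement. A symplectic resolution should have a {\em vertex function} at each fixed point, a series in $u$ that counts rational curves \cite{O}. The matrix of elliptic classes should carry these functions to the vertex functions of the mirror variety, which are series in $z$. Dinkins \cite{Di} proved this for $T^*G/B$ in type A, and Botta and Dinkins \cite{BD} for bow varieties of finite type A.

For general $G$, expected mirror pairs are indexed by two sets $J,K$ of simple roots, cf.\ \cite{GW}. Let $e_K$ be the sum of the root vectors indexed by $K$. The {\em parabolic Slodowy variety} $\X_{K,J}\subset T^*G/P_J$ is the preimage of the Slodowy slice at $e_K$ under the moment map. Its mirror is the variety $\X^\vee_{J,K}$ of $G^\vee$. The setting of \cite{RW} is $J=K=\emptyset$.

The usual definition of vertex functions needs a presentation as a GIT quotient of the kind that quiver varieties have, so a substitute is required. In type A the vertex function of $T^*G/B$ is the generating series of $\chi_y$-genera of Laumon spaces, studied in \cite{BFS}. These are partial compactifications of the spaces of based maps $\PP^1\to G/B$. We use the motivic Chern classes of the spaces of based maps themselves, which exist for every $G/P$.

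\subsection{The result}
Let $\VV_\sigma$ and $\VV^\vee_{\om^{-1}}$ be the normalized vertex functions of $\X_{K,J}$ and $\X^\vee_{J,K}$ obtained in this way. Theorem \ref{main} states that for all $G$, $J$ and $K$
\begin{equation}\label{intro}
\VV^\vee_{\om^{-1}}=\sum_\sigma \frac{E_\sigma(X^J_\om)}{E_\sigma(X^J_\sigma)}\;\VV_\sigma .
\end{equation}
Here $X^J_\om\subset G/P_J$ is a Schubert variety, and $\sigma,\om$ index the fixed points of $\X_{K,J}$. Applying \eqref{intro} to both $G$ and $G^\vee$, with $J=K=\emptyset$, and eliminating the vertex functions gives the theorem of \cite{RW}; see Remarks \ref{rem:inverse} and \ref{rem:RW}. Theorem \ref{KM} extends the duality of elliptic classes, in the inverse form, to every generalized Cartan matrix and all $J,K$.

We compare our vertex functions with virtual counts of quasimaps only for full flags of type A (Remark \ref{rem:mac}). In the other cases the motivic series is our definition. We do not construct vertex functions for infinite dimensional groups.

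The proof starts from a geometric recursion for spaces of maps. For $G/B$ it is a form of Cherednik's quantum affine KZ equation. The self-duality of the asymptotic solution of that equation, and its connection coefficients for simple reflections, are due to van Meer and Stokman \cite{vMS,vM,St}. Lemma \ref{flat} and the analytic parts of Propositions \ref{dual} and \ref{star} are versions of their results and follow their strategy. We prove them in full because we need exact normalizations. Passing to partial flags by specializing $u$ is an idea used in type A in \cite{BD}.

\section{Preliminaries}\label{sec:prelim}

Let $\alpha_i$ ($i\in I$) be the simple roots, $\varpi_i$ the fundamental weights, $\Phi_\pm$ the positive and negative roots, and $Q,Q^\vee$ the root and coroot lattices. A subset $J\subset I$ determines a parabolic subgroup $P_J$, a subgroup $W_J$ of the Weyl group $W$, a root system $\Phi_J$, and the set $W^J$ of shortest representatives of $W/W_J$.

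For $\beta=\sum b_i\alpha_i$ and $d=\sum d_i\alpha_i^\vee$ put $z^\beta=\prod z_i^{b_i}$, $u^d=\prod u_i^{d_i}$, $|d|=\sum d_i$ and $(u/h)^d=h^{-|d|}u^d$. We write $(wz)^\beta=z^{w^{-1}\beta}$ and $(q^\mu z)^\beta=q^{\langle\beta,\mu\rangle}z^\beta$. The substitution $z^\beta\mapsto z^{w\beta}$ is denoted by $w^z$. The same notation applies to $u$. For $G^\vee$ the roles of $z$ and $u$ are exchanged.

Fix $0<|q|<1$ and $h\in\CC^*$ with $h^k\notin q^\ZZ$ for all $k\neq0$, and put $h^\vee=1/(qh)$. Let $(x_1,\dots,x_r)_n=\prod_j\prod_{0\le k<n}(1-q^kx_j)$, and
\begin{gather*}
\delta(a,b)=\frac{(qab,\frac1{ab},q,q)_\infty}{(qa,\frac1a,qb,\frac1b)_\infty},\qquad
c(x)=\frac{1-hx}{1-x},\qquad \phi(x)=\frac{(qhx)_\infty}{(qx)_\infty},\\
\Gamma(x)=\frac{(qhx,\frac xh,q,q)_\infty}{(qx,x,qh,\frac1h)_\infty}=\delta(x^{-1},h)\,\frac{\phi(x)}{\phi(x^{-1})}.
\end{gather*}
The function $\delta$ is that of \cite{RW}. It satisfies $\delta(a^{-1},b^{-1})=-\delta(a,b)$ and $\delta(qa,b)=b^{-1}\delta(a,b)$. The function $\Gamma$ vanishes at $h$ and $h^\vee$, and it does not change when the parameter $h$ is replaced by $h^\vee$.

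\subsection{Elliptic classes}
We substitute $\zeta_i=z_i$, $\nu_i=u_i^{-1}$ in the notation of \cite{RW}. By \cite{RW19}, the class $E_\sigma(X_\id)$ is $1$ for $\sigma=\id$ and $0$ otherwise, and for $\om s_i>\om$
\begin{equation}\label{BS}
E_\sigma(X_{\om s_i})=\delta(z^{\sigma\alpha_i},u_i^{-1})\,s_i^uE_\sigma(X_\om)+\delta(z^{\sigma\alpha_i},h)\,s_i^uE_{\sigma s_i}(X_\om).
\end{equation}
Hence $E_\sigma(X_\om)=0$ unless $\sigma\le\om$, and $E_\sigma(X_\sigma)=\prod_{\beta\in\Phi_+\cap\sigma\Phi_-}\delta(z^{-\beta},h)$. By \cite[\S6.2]{KRW}, the local classes in $G/P_J$ are
\begin{equation}\label{push}
E_\sigma(X^J_\om)=\sum_{w\in W_J}E_{\sigma w}(X_\om)\big|_{u_j=h\ (j\in J)},\qquad\sigma,\om\in W^J.
\end{equation}
In particular $E_\sigma(X^J_\sigma)=E_\sigma(X_\sigma)$. Define
\begin{gather*}
W_{K,J}=\{\sigma\in W^J:\ \sigma^{-1}\alpha_k\in\Phi_+\setminus\Phi_J\text{ for all }k\in K\},\\
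\LL=\{(z,u):\ z_k=h^\vee\ (k\in K),\ \ u_j=h\ (j\in J)\}.
\end{gather*}
An element $\sigma\in W^J$ lies in $W_{K,J}$ if and only if $s_k\sigma'>\sigma'$ for all $k\in K$ and all $\sigma'\in\sigma W_J$. Another equivalent condition is that $\sigma^{-1}\in W^K$ and $\sigma\Phi_J\cap\Phi_K=\emptyset$. Thus inversion maps $W_{K,J}$ onto $W_{J,K}$. The set $W_{K,J}$ indexes the fixed points $(\sigma P_J,e_K)$ of $\X_{K,J}$.

At a general point of $\LL$ we have $z^\beta,u^{\beta^\vee}\notin q^\ZZ$ for all roots $\beta$, and $hz^{-\beta}\notin q^\ZZ$ for $\beta>0$. So all $E_\sigma(X_\om)$ are finite there, and all $E_\sigma(X_\sigma)$ are nonzero. Put
\[
S_{\sigma,\om}=\frac{E_\sigma(X^J_\om)}{E_\sigma(X^J_\sigma)}\Big|_\LL,\qquad\sigma,\om\in W_{K,J}.
\]
Let $S^\vee$ be the same matrix for $G^\vee$, with $J\leftrightarrow K$, $z\leftrightarrow u$, $h\leftrightarrow h^\vee$. These exchanges preserve $\LL$.

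\subsection{Motivic Chern classes}
Let $T$ be the adjoint torus. We regard $(z,q)$ as coordinates on $\T=T\times\CC^*$. Let $y$ be an isolated fixed point of a smooth quasi-projective $\T$-variety $R$, and let $Y\subset R$ be invariant and constructible. We denote by $\mc_y(Y)$ the equivariant motivic Chern class $mC_{-h}(Y)$, restricted to $y$ and divided by $\lambda_{-1}(T^*_yR)$. We use the following properties \cite{BSY,AMSS,FRW}.
\begin{itemize}
\item The class is additive in $Y$ and multiplicative for products. It depends only on an invariant neighbourhood of $y$, and is unchanged by closed embeddings of $R$. A line whose coordinate has weight $a$ has class $c(a)$.
\item Suppose $f:R'\to R$ is proper, equivariant and injective on $Y'$, with finitely many fixed points $y'$ over $y$. Then $\mc_y(f(Y'))=\sum\mc_{y'}(Y')$.
\item Suppose $Y=\widetilde Y\setminus D$, where $\widetilde Y$ is smooth and proper over $R$, and $D$ has simple normal crossings. Then $mC_{-h}(Y)$ is the push-forward of $\lambda_{-h}\Omega^1(\log D)\otimes\mathcal O(-D)$.
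\end{itemize}
The next lemma is a limit argument of the kind used in \cite{FRW}.

\begin{lemma}\label{limit}
Let $R$ be a representation whose coordinates have weights $q^kz^\beta$ with $k\ge1$ and $\beta\ge0$. For general $z$, the function $\mc_0(Y)(\tau z)$ is bounded as $\tau\to\infty$. If $Y^T=\emptyset$, then $\mc_0(Y)$ is regular at $z=0$ and vanishes there.
\end{lemma}

\begin{proof}
By additivity we may assume $Y=\widetilde Y\setminus D$ as above. Localize to the components $F$ of $\widetilde Y^\T$, which are compact. A conormal Chern root $a$ of $F$ contributes $(1-h)a/(1-a)$ if it belongs to a component of $D$ containing $F$, and $c(a)$ otherwise. Nothing else depends on $z$. Both factors have finite limits at $a=0,\infty$, which proves the first claim.

Let $Y^T=\emptyset$ and let $\mu$ be a regular dominant coweight. Consider the flow that multiplies a coordinate of weight $a$ by $\tau^{\langle a,\mu\rangle}$, and its fixed component containing $F$. The Bia\l ynicki-Birula cell of points that converge to this component as $\tau\to\infty$ maps into $R^T$. Hence it lies in a component of $D$, and the conormal weight $a$ of that component satisfies $\langle a,\mu\rangle>0$. So the contribution of $F$, evaluated at $\tau^\mu z$, tends to $0$ as $\tau\to0$. Now $\mc_0(Y)$ is a Laurent polynomial divided by $\prod(1-q^kz^\beta)$. We have shown that every monomial $z^\gamma$ of the numerator has $\langle\gamma,\mu\rangle>0$ for all such $\mu$. Therefore $\gamma\ge0$ and $\gamma\ne0$.
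\end{proof}

\section{The vertex function and its recursion}

Embed $G/P_J$ in $\prod_{i\notin J}\PP(V_i)$, where $V_i$ is the fundamental representation with highest weight vector $v_i$. A map $\PP^1\to G/P_J$ of degree $d=(d_i)_{i\notin J}$ sending $0$ to the base point is given by nowhere vanishing polynomials $p_i\in V_i[t]$ of degree $d_i$ with $p_i(0)=v_i$. These maps form a subset $M^d_J$ of the affine space of all tuples with $p_i(0)=v_i$ and $\deg p_i\le d_i$. The origin $y$ of this space is the constant tuple. The coordinate at $t^k$ times a vector of weight $\lambda$ in $V_i$ has weight $q^kz^{\varpi_i-\lambda}$. The {\em vertex function} is
\[
\V_J(z,u;h)=\sum_d\mc_y(M^d_J)\,(u/h)^d .
\]
We write $\V=\V_\emptyset$. Degrees are identified with elements of $Q^\vee$ modulo the span of the $\alpha_j^\vee$, $j\in J$.

\begin{example}\label{proj}\rm
Suppose $G/P_J=\PP(V_i)$. A polynomial $p$ with $p(0)=v_i$ and $\deg p\le d$ factors uniquely as $gp'$, where $p'\in M^{d'}_J$ and $g$ is a scalar polynomial with $g(0)=1$ and $\deg g\le d-d'$. Multiplication is a finite map of the ambient affine spaces, since it is graded and only the origin maps to the origin. The factors $g$ contribute $\sum_d\frac{(qh)_d}{(q)_d}(u_i/h)^d=(qu_i)_\infty/(u_i/h)_\infty$. Hence
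\[
\V_J=\frac{(u_i/h)_\infty}{(qu_i)_\infty}\sum_{d\ge0}\ \prod_{\lambda}\frac{(qhz^{\varpi_i-\lambda})_d}{(qz^{\varpi_i-\lambda})_d}\,(u_i/h)^d,
\]
with $\lambda$ running over the weights of $V_i$. For $\SL_2$ the sum is ${}_2\phi_1(qh,qhz;qz;u/h)$.
\end{example}

Let $\M\subset\prod_{i\notin J}\PP(V_i[t,t^{-1}])$ consist of the tuples $p$ such that $p_i(t)\ne0$ and $([p_i(t)])\in G/P_J$ for all $t\in\CC^*$. The group $G(\CC[t,t^{-1}])$ acts on $\M$. For $w\in W/W_J$ and a degree $d$ let $(w,d)$ denote the fixed point $([t^{d_i}wv_i])$, so that $y=(\id,0)$.

For $\xi\in Q^\vee\otimes\RR$ assign the degree $k+\langle\lambda,\xi\rangle$ to $t^k$ times a vector of weight $\lambda$. Let $\tp_\xi p$ and $\bt_\xi p$ be the tuples of highest and lowest homogeneous parts of $p\in\M$. Their values at $t=1$ are the limits of $\exp(\tau\xi)p(e^\tau)$ as $\tau\to\pm\infty$. So these values lie in $G/P_J$, and by homogeneity they are fixed by $\exp(2\pi\sqrt{-1}\,\xi)$. The fixed locus of this element is the union of the orbits of its connected centralizer through the $T$-fixed points. Call $\langle\beta,\xi\rangle=n$, for $\beta\in\Phi_+$ and $n\in\ZZ$, the {\em wall} $(\beta,n)$. We conclude:
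\begin{itemize}
\item if $\xi$ lies on no wall, then $\tp_\xi p$ and $\bt_\xi p$ are of the form $(w,d)$;
\item if $\xi$ lies only on the wall $(\beta,n)$, then they lie in orbits of such points under the group $L\cong\SL_2$ generated by $\mathfrak g_{-\beta}t^n$ and $\mathfrak g_\beta t^{-n}$.
\end{itemize}
For $\xi$ on no wall and $x=(w,d)$ put
\[
N^\xi_x=\mc_y\{p\in\M:\ \bt_\xi p=y,\ \tp_\xi p=x\}.
\]
The set in braces is constructible in a finite dimensional space and depends only on the alcove of $\xi$. Let $\xi_0$ be a general dominant point very close to $0$. For $\xi=\xi_0$ and fixed $d$ these sets partition $M^d_J$.

Let $\mu\in Q^\vee$. Multiplying the vectors of weight $\lambda$ in $V_i$ by $t^{\langle\varpi_i-\lambda,\mu\rangle}$ preserves $\M$ and $y$, and carries the $\xi$-grading to a shift of the $(\xi+\mu)$-grading. Therefore
\begin{equation}\label{period}
N^{\xi+\mu}_{(w,\,d+\mu-w^{-1}\mu)}(z)=N^\xi_{(w,d)}(q^\mu z).
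\end{equation}
We write $\xi\xrightarrow{\beta,n}\xi'$ if $(\beta,n)$ is the only wall between $\xi$ and $\xi'$, and $\langle\beta,\xi\rangle<n<\langle\beta,\xi'\rangle$. The following recursion is analogous to the Demazure--Lusztig recursion for Schubert cells in \cite{AMSS}.

\begin{proposition}\label{wall}
Let $\xi\xrightarrow{\beta,n}\xi'$, $a=q^nz^\beta$ and $x=(w,d)$. Put $b=1$ if $\beta\in\Phi_J$, and $b=c(a)$ otherwise. If $w^{-1}\beta\in\Phi_J$, then $N^\xi_x=bN^{\xi'}_x$. If $w^{-1}\beta\in\Phi_+\setminus\Phi_J$ and $x^+=(s_\beta w,\,d+nw^{-1}\beta^\vee)$, then
\[
N^\xi_x=\frac b{c(a)}\Big(N^{\xi'}_x+\frac{1-h}{1-a}N^{\xi'}_{x^+}\Big),\qquad
N^\xi_{x^+}=\frac b{c(a)}\Big(\frac{(1-h)a}{1-a}N^{\xi'}_x+hN^{\xi'}_{x^+}\Big).
\]
\end{proposition}

\begin{proof}
Let $\xi_*$ be a general point of the common face of the two alcoves, and
\[
Y=\{p\in\M:\ \bt_{\xi_*}p\in Ly,\ \tp_{\xi_*}p\in Lx\},\qquad\pi=\tp_{\xi_*}:Y\to Lx .
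\]
The group $L$ preserves the $\xi_*$-grading. So $Y$ is an $L$-invariant subset of a finite dimensional $L$-invariant product $R$ of projective spaces, and $\pi$ is equivariant. The extreme parts of $p$ for $\xi$ and $\xi'$ are obtained by first taking the extreme parts for $\xi_*$.

Let $U=\exp(\mathfrak g_{-\beta}t^n)$. Its coordinate has weight $a$, and its generator raises the $\xi$-degree and lowers the $\xi'$-degree. In the first case of the proposition $Lx$ is a point. In the second $Lx=Ux\cup\{x^+\}\cong\PP^1$. There the fibres of $\tp_\xi$ are $\{x\}$ and its complement, and the fibres of $\tp_{\xi'}$ are $Ux$ and $\{x^+\}$.

Let $R_y\subset R$ be the affine chart centred at $y$. For $p\in Y$ the conditions $p\in R_y$, $\bt_{\xi_*}p\in Uy$ and $\bt_\xi p=y$ are equivalent. Hence if $C\subset Lx$ is a fibre of $\tp_\xi$, then $\mc_y(\pi^{-1}C)$ is the corresponding $N^\xi$. On the other hand, $\bt_{\xi'}p=y$ means that $p$ lies in the linear subspace $R_0=\{\bt_{\xi_*}=y\}$ of $R_y$. If $\beta\in\Phi_J$, then $Ly=\{y\}$ and $Y\subset R_0$. Otherwise $U\times R_0\to R_y$ is a closed embedding whose image contains $Y\cap R_y$. A fibre $C'\subset Lx$ of $\tp_{\xi'}$ is $U$-invariant, so in both situations $\mc_y(\pi^{-1}C')$ is $b$ times the corresponding $N^{\xi'}$. This settles the first case. In the second it gives
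\[
\mc_y(Y)=N^\xi_x+N^\xi_{x^+}=b\,(N^{\xi'}_x+N^{\xi'}_{x^+}).
\]
Finally embed $Y$ in $R\times Lx$ as the graph of $\pi$ and push forward to $R$. Over each of the two affine charts of $Lx$, a root subgroup of $L$ identifies the graph with the product of the chart and the central fibre. Thus
\[
\mc_y(Y)=c(a)\mc_y(\pi^{-1}x)+c(a^{-1})\mc_y(\pi^{-1}x^+)=c(a)N^\xi_x+c(a^{-1})\,b\,N^{\xi'}_{x^+}.
\]
Solving these linear equations gives the formulas.
\end{proof}

\section{Normalization and the dual recursion}

In this section $J=\emptyset$. Choose $h^{1/2}$ and put $\epsilon=h^{-1/2}-h^{1/2}$. The function $k_\xi(\gamma)=2\lfloor\langle\gamma,\xi\rangle\rfloor+1$ is odd in the root $\gamma$. Define
\[
\ell_\xi(w)=\frac12\sum_{\gamma>0}\big(k_\xi(\gamma)-k_\xi(w\gamma)\big),\qquad
\Psi^\xi_w=h^{\ell_\xi(w)/2}\sum_dN^\xi_{(w,d)}(u/h)^d .
\]
Write $\Psi=(\Psi^{\xi_0}_w)_{w\in W}$, and let $\ee$ be the basis vector at $\id$. Since $\ell_{\xi_0}$ is the length $\ell$, we have $\V=\Lambda\Psi$, where $\Lambda f=\sum_wh^{-\ell(w)/2}f_w$. A $T$-fixed map is constant, so Lemma \ref{limit} gives
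\begin{equation}\label{init}
\Psi\in\CC[[z,u]]^W,\qquad\Psi(0,u)=\Psi(z,0)=\ee .
\end{equation}

For general $\eta\in Q\otimes\RR$ and $\xi\in Q^\vee\otimes\RR$ define the matrices $A^\eta_{\beta,n}=1+\epsilon\,\mathsf a^\eta$ and $B^\xi_{\gamma,m}=1+\epsilon\,\mathsf b^\xi$ by
\begin{align*}
(\mathsf a^\eta f)_w&=\frac{(q^nz^\beta)^{\lceil-\langle w\eta,\beta^\vee\rangle\rceil}\,u^{-nw^{-1}\beta^\vee}}{1-q^nz^\beta}\,f_{s_\beta w},\\
(\mathsf b^\xi f)_w&=\frac{(q^mu^{\gamma^\vee})^{\lceil-\langle w\gamma,\xi\rangle\rceil}\,z^{-mw\gamma}}{1-q^mu^{\gamma^\vee}}\,f_{ws_\gamma}.
\end{align*}
For $\mu\in Q^\vee$ and $\lambda\in Q$ put
\[
(\Tr_\mu f)_w=u^{\mu-w^{-1}\mu}f_w(q^\mu z,u),\qquad(\Tr^\vee_\lambda f)_w=z^{\lambda-w\lambda}f_w(z,q^\lambda u).
\]
After the reindexing $w\mapsto w^{-1}$, the operators $B$ and $\Tr^\vee$ are the operators $A$ and $\Tr$ of $G^\vee$. Substitution gives the following relations and their duals:
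\begin{equation}\label{shift}
\Tr_\mu A^\eta_{\beta,n}=A^\eta_{\beta,n+\langle\beta,\mu\rangle}\Tr_\mu,\qquad
\Tr_\mu B^\xi_{\gamma,m}=B^{\xi+\mu}_{\gamma,m}\Tr_\mu,\qquad
\Tr_\mu\Tr^\vee_\lambda=\Tr^\vee_\lambda\Tr_\mu .
\end{equation}
Let $\eta_0$ be the analogue of $\xi_0$ for $G^\vee$. We omit the superscripts $\eta_0$ and $\xi_0$ of $A$ and $B$.

\begin{proposition}\label{norm}
If $\xi\xrightarrow{\beta,n}\xi'$, then $\Psi^\xi=A_{\beta,n}\Psi^{\xi'}$. Moreover $\Psi^{\xi+\mu}=\Tr_\mu\Psi^\xi$.
\end{proposition}

\begin{proof}
The functions $k_\xi$ and $k_{\xi'}$ differ only at $\pm\beta$, and $k_\xi(s_\beta\gamma)=k_{\xi'}(\gamma)-2n\langle\gamma,\beta^\vee\rangle$. For $w^{-1}\beta>0$ it follows that
\[
\ell_{\xi'}(w)=\ell_\xi(w),\qquad\ell_\xi(s_\beta w)+1=\ell_{\xi'}(s_\beta w)-1=\ell_\xi(w)+2n|w^{-1}\beta^\vee| .
\]
Also $\ell_{\xi+\mu}(w)=\ell_\xi(w)+2|\mu-w^{-1}\mu|$ for all $w$. Insert these in Proposition \ref{wall} and \eqref{period}.
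\end{proof}

\begin{lemma}\label{flat}
If $\xi\xrightarrow{\beta,n}\xi'$ and $\eta\xrightarrow{\gamma^\vee,m}\eta'$, then $A^\eta_{\beta,n}B^{\xi'}_{\gamma,m}=B^\xi_{\gamma,m}A^{\eta'}_{\beta,n}$.
\end{lemma}

\begin{proof}
Row $w$ of $\mathsf a^\eta-\mathsf a^{\eta'}$ and of $\mathsf b^\xi-\mathsf b^{\xi'}$ is zero unless $w\gamma=\mp\beta$. In that case $s_\beta w=ws_\gamma$, and both rows have the single entry $\pm(q^{mn}z^{m\beta}u^{n\gamma^\vee})^{\pm1}$ in this column. So the terms linear in $\epsilon$ agree.

For the quadratic terms take $\xi'=s_\beta\xi+n\beta^\vee$ and $\eta'=s_\gamma\eta+m\gamma$, and let $r=\langle w\gamma,\beta^\vee\rangle$. Denote by a subscript the nonzero entry of a row. Then
\[
\mathsf b^{\xi'}_{s_\beta w}/\mathsf b^\xi_w=(q^{mn}z^{m\beta}u^{n\gamma^\vee})^r=\mathsf a^{\eta'}_{ws_\gamma}/\mathsf a^\eta_w,
\]
which says that $\mathsf a^\eta\mathsf b^{\xi'}=\mathsf b^\xi\mathsf a^{\eta'}$.
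\end{proof}

Let $\mu\in Q^\vee$ be dominant, and let $(\beta_1,n_1),\dots,(\beta_r,n_r)$ be the successive walls met by $\xi(\tau)=\xi_0+\tau\mu$, $0\le\tau\le1$. Put
\[
\A_\mu=A_{\beta_1,n_1}\cdots A_{\beta_r,n_r}\Tr_\mu,\qquad(\A_\mu f)(z,u)=\mathbf A(z,u)f(q^\mu z,u).
\]
Proposition \ref{norm} gives $\A_\mu\Psi=\Psi$. Define $\B_\lambda$ and $\mathbf B$ dually.

\begin{lemma}\label{unique}
The matrix $\mathbf A$ is polynomial in $u$, and $\mathbf A(0,u)\ee=\mathbf A(z,0)\ee=\ee$. The matrix $\mathbf A(0,u)$ is triangular with diagonal entries $u^{\mu-w^{-1}\mu}$. A solution of $\A_\mu f=f$ that is a power series in the variables $z_j$ with $\langle\alpha_j,\mu\rangle>0$ is determined by its constant term.
\end{lemma}

\begin{proof}
An entry of $\mathbf A$ is a sum over step functions $w(\tau)$ that may jump from $w$ to $s_{\beta_j}w$ at the $j$-th wall. At such a jump $\xi(\tau)-w(\tau)^{-1}\xi(\tau)$ changes by $n_jw^{-1}\beta_j^\vee$. Hence the exponent of $u$ in the corresponding term is
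\[
\int_0^1\big(\mu-w(\tau)^{-1}\mu\big)\,d\tau+w(1)^{-1}\xi_0-w(0)^{-1}\xi_0 .
\]
The integrand is $\ge0$, the exponent lies in $Q^\vee$, and $\xi_0$ is small. So the exponent is $\ge0$. The identities for $\ee$ now follow from \eqref{init}. At $z=0$, row $w$ of $A_{\beta,n}$ has an off-diagonal entry only if $s_\beta w>w$, which gives triangularity.

Give $z^\beta$ the degree $\langle\beta,\mu\rangle$; all $z^{\beta_j}$ have positive degree. The lowest part $f_k$ of a solution satisfies $f_k=q^k\mathbf A(0,u)f_k$. For $k>0$ this forces $f_k=0$.
\end{proof}

\begin{proposition}\label{dual}
The series $\prod_{\beta>0}(qz^\beta,qu^{\beta^\vee})_\infty\cdot\Psi$ is an entire function of $(z,u)$. The vertex function $\V^\vee$ of $G^\vee/B^\vee$ satisfies $\V^\vee(u,z;h)=\V(z,u;h)$.
\end{proposition}

\begin{proof}
Take $\mu$ and $\lambda$ regular. Lemma \ref{flat}, applied to each pair of walls, and \eqref{shift} show that $\A_\mu$ and $\B_\lambda$ commute. So $\B_\lambda\Psi$ is a power series fixed by $\A_\mu$, and its value at $z=0$ is $\mathbf B(0,u)\ee=\ee$. By Lemma \ref{unique}, $\B_\lambda\Psi=\Psi$. Since $\Psi(z,0)=\ee$, the same lemma for $G^\vee$ gives $\Psi_w(z,u)=\Psi^\vee_{w^{-1}}(u,z)$. Applying $\Lambda$ proves the second claim.

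If all $|u_i|<1$, then $\mathbf A(0,u)$ has the simple eigenvalue $1$, and its other eigenvalues lie in the open unit disc. Its powers are therefore locally uniformly bounded. We have $\mathbf A(q^{N\mu}z,u)=\mathbf A(0,u)+O(q^N)$ and $\mathbf A(0,u)\ee=\ee$. Hence $\A_\mu^{N+1}\ee-\A_\mu^N\ee=O(q^N)$, locally uniformly away from the poles. The limit of $\A_\mu^N\ee$ is $\Psi$ by Lemma \ref{unique}. By \eqref{shift} this reads
\begin{equation}\label{prod}
\Psi=A_{\beta_1,n_1}A_{\beta_2,n_2}\cdots\,\ee,
\end{equation}
with one factor for every wall with $n\ge1$. Thus $\prod(qz^\beta)_\infty\cdot\Psi$ is holomorphic for all $z$ and $|u_i|<1$. The equations $\Psi=\B_\lambda^N\Psi$ continue it to all $u$. Their matrices are polynomial in $z$, and each denominator $1-q^mu^{\gamma^\vee}$, $m\ge1$, occurs at most once.
\end{proof}

\section{Reflections and specializations}

\begin{proposition}\label{star}
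For every $i\in I$,
\begin{equation}\label{three}
\Gamma(u_i)\,s_i^u\V=\delta(z_i,u_i^{-1})\,\V+\Gamma(z_i)\,s_i^z\V .
\end{equation}
\end{proposition}

\begin{proof}
Define vectors $F^z,F^u$ and a function $\Theta$ by
\begin{gather*}
F^z_w=s_i^z(A_{\alpha_i,0}\Psi)_{s_iw},\qquad F^u_w=s_i^u(B_{\alpha_i,0}\Psi)_{ws_i},\\
\Theta(x)=\frac{h^{1/2}\Gamma(x)}{c(x^{-1})}=-\frac1\epsilon\,\frac{(qhx,qx/h,q,q)_\infty}{(qx,qx,qh,q/h)_\infty}.
\end{gather*}
Summing over the pairs $\{w,s_iw\}$ gives $\Lambda F^z=h^{-1/2}c(z_i^{-1})s_i^z\V$, and dually for $F^u$. So \eqref{three} is the image under $\Lambda$ of the identity
\begin{equation}\label{vec}
\Theta(u_i)F^u=\delta(z_i,u_i^{-1})\Psi+\Theta(z_i)F^z,
\end{equation}
which we now prove.

Let first $G=\SL_2$. Watson's formula \cite[(4.3.2)]{GR} states that
\[
{}_2\phi_1(a,b;c;x)=\frac{(b,\frac ca,ax,\frac q{ax})_\infty}{(c,\frac ba,x,\frac qx)_\infty}\,{}_2\phi_1\Big(a,\frac{aq}c;\frac{aq}b;\frac{cq}{abx}\Big)+(a\leftrightarrow b).
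\]
For $(a,b,c,x)=(qh,qhz,qz,\frac1{hu})$ this is \eqref{three}, by Example \ref{proj}. By \eqref{prod}, no term of \eqref{vec} changes under $h^{1/2}\mapsto-h^{-1/2}$. Hence the difference of the two sides is annihilated by both $f_\id+h^{-1/2}f_s$ and $f_\id-h^{1/2}f_s$. As $h\ne-1$, it is zero.

For general $G$ choose $\mu$ with $\langle\alpha_i,\mu\rangle=0$ and $\langle\alpha_j,\mu\rangle>0$ for $j\ne i$. We claim that $\A_\mu$ fixes $F^z$ and $F^u$. The roots $s_i\beta_j$ are positive, so Proposition \ref{norm} along the segment $s_i\xi(\tau)$ shows that $\Psi^{s_i\xi_0}=A_{\alpha_i,0}\Psi$ is fixed by $A_{s_i\beta_1,n_1}\cdots A_{s_i\beta_r,n_r}\Tr_\mu$. The involution $f_w\mapsto s_i^zf_{s_iw}$ conjugates this operator to $\A_\mu$. Next, Lemma \ref{flat} for $s_i\eta_0\to\eta_0$ and \eqref{shift} show that $B_{\alpha_i,0}\Psi$ is fixed by $A^{s_i\eta_0}_{\beta_1,n_1}\cdots A^{s_i\eta_0}_{\beta_r,n_r}\Tr_\mu$. The involution $f_w\mapsto s_i^uf_{ws_i}$ conjugates this operator to $\A_\mu$. The claim follows.

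The scalar factors in \eqref{vec} commute with $\A_\mu$. For general $z_i$ and $u$, all terms are holomorphic at $z_j=0$ ($j\ne i$). By Lemma \ref{unique} it is enough to check \eqref{vec} there. At these points the factors of \eqref{prod} with $\beta\ne\alpha_i$ fix all vectors supported on $\{\id,s_i\}$. So $\Psi$ becomes the vector of $\SL_2$ in the variables $z_i,u_i$, extended by zero, and the rank one case applies.
\end{proof}

The next argument is modelled on the uniqueness of Baker--Akhiezer functions \cite{Ch}.

\begin{lemma}\label{rigid}
Let $F$ satisfy \eqref{three} for all $i$. Assume that $g(u)\prod_{\beta>0}(z^\beta)_\infty\cdot F$ is entire for some entire $g$ with $g(0)\neq0$. Assume that the Taylor coefficients of $F$ in $u$ are rational in $z$, bounded at infinity on general rays, and zero at $z=0$. Then $F=0$.
\end{lemma}

\begin{proof}
We show by induction on the height of $\beta>0$ that $F$ has no pole along $z^\beta=1$, and that for $n\ge1$
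\begin{equation}\label{res}
(1-q^nz^\beta)F=C(z)\,u^{n\beta^\vee}F(s_\beta z,u)\qquad\text{on the divisor }q^nz^\beta=1,
\end{equation}
with $C$ independent of $u$.

Let $\beta=\alpha_i$. A polar part $R/(1-z_i)$ of $F$ would give the term $-2R/(1-z_i)^2$ on the right of \eqref{three} and no double pole on the left. Hence $R=0$. Along $z_i=q^n$ the functions $F$ and $s_i^uF$ are regular, $\Gamma(q^n)$ is finite and nonzero, and the residue of $\delta(z_i,u_i^{-1})$ is a constant times $u_i^n$. The residue of \eqref{three} there gives \eqref{res}, after applying $s_i^z$.

Assume the statements for $\beta\ne\alpha_i$, and write \eqref{three} as $\Gamma(z_i)s_i^zF=\Gamma(u_i)s_i^uF-\delta(z_i,u_i^{-1})F$. The first statement for $s_i\beta$ follows at once. On the divisor $q^nz^\beta=1$ put $z'=s_\beta z$, so that $z_i'=q^{n\langle\alpha_i,\beta^\vee\rangle}z_i$. By quasi-periodicity of $\delta$, the right side times $1-q^nz^\beta$ restricts to
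\[
Cu^{ns_i\beta^\vee}\big(\Gamma(u_i)F(z',s_iu)-\delta(z'_i,u_i^{-1})F(z',u)\big)=Cu^{ns_i\beta^\vee}\Gamma(z_i')F(s_iz',u).
\]
This is \eqref{res} for $s_i\beta$ at the point $s_iz$.

By \eqref{res}, a nonzero coefficient of $F$ of lowest degree in $u$ has no poles. It is then a polynomial that is bounded on general rays and vanishes at $0$, a contradiction.
\end{proof}

Equation \eqref{three} is the same for $h$ and $h^\vee$. By Lemma \ref{limit} and Proposition \ref{dual}, Lemma \ref{rigid} applies to the difference of the two vertex functions. We obtain
\begin{equation}\label{euler}
\V(z,u;h)=\V(z,u;h^\vee)=\V^\vee(u,z;h^\vee).
\end{equation}
In type A the first equality corresponds to a transformation formula of \cite{NS}.

\begin{remark}\label{rem:mac}\rm
Let $\lambda$ run over the orbit of a minuscule coweight. Put $r(x)=\Gamma(x)/\Gamma(qx)=r(\frac1{qx})$ and
\[
D_\lambda=u^\lambda\prod_{\beta>0,\ \langle\beta,\lambda\rangle=1}r(z^\beta)\cdot\V(q^\lambda z,u).
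\]
Evaluating \eqref{three} at $q^\lambda z$ gives $\Gamma(u_i)s_i^uD_\lambda=\delta(z_i,u_i^{-1})D_\lambda+\Gamma(z_i)s_i^zD_{s_i\lambda}$. Lemma \ref{rigid} for $(\sum D_\lambda)/(\sum u^\lambda)-\V$ shows that $\sum D_\lambda=(\sum u^\lambda)\V$. By Proposition \ref{dual} the dual equation in $u$ holds too. For $\SL_n$ it says that $\V\cdot\prod_{\gamma>0}(qu^{\gamma^\vee})_\infty/(u^{\gamma^\vee}/h)_\infty$ is the normalized series solution of Macdonald's equation with parameters $(q,qh)$. Up to rescaling of variables, this solution is the generating series of Laumon spaces \cite[\S1.3]{BFS} and the quasimap vertex function of $T^*G/B$ \cite{Di}.
\end{remark}

\begin{proposition}\label{parab}
For every $J\subset I$,
\[
\V\big|_{u_j=h\ (j\in J)}=\prod_{\beta\in\Phi_J\cap\Phi_+}\phi(z^\beta)\cdot\V_J .
\]
\end{proposition}

\begin{proof}
Fix a regular dominant $\mu$ and let $\xi$ lie on the segment from $\xi_0$ to $\xi_0+\mu$. For $w\in W/W_J$ let $Z^\xi_w=\sum_dN^\xi_{(w,d)}(u/h)^d$ be the series of $G/P_J$. From the meromorphic functions $\Psi^\xi$ of $G/B$ form
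\[
\bar Z^\xi_w=\prod_{\beta\in\Phi_J\cap\Phi_+}\ \prod_{n>\langle\beta,\xi\rangle}c(q^nz^\beta)^{-1}\cdot\sum_{w'\in wW_J}h^{-\ell_\xi(w')/2}\,\Psi^\xi_{w'}\big|_{u_j=h\ (j\in J)} .
\]
By Proposition \ref{dual} the restriction exists, and $\bar Z^{\xi_0}$ is holomorphic at the origin of the remaining variables.

We claim that $\bar Z$ satisfies the same recursions as $Z$. After the restriction, $(u/h)^{w'^{-1}d}$ depends only on the coset of $w'$, for every $d\in Q^\vee$. This gives the relation coming from \eqref{period}. Now sum the formulas of Proposition \ref{wall} for $G/B$ over a coset. If $w^{-1}\beta\notin\Phi_J$, the sign of $w'^{-1}\beta$ is constant on the coset, and we get the formulas for $G/P_J$ with $b=c(a)$. If $w^{-1}\beta\in\Phi_J$, the coset splits into pairs $\{w',s_\beta w'\}$. Adding the two formulas for each pair gives multiplication by $c(a)$. In both cases the prefactor of $\bar Z$ supplies $c(a)^{-1}$ exactly when $\beta\in\Phi_J$. This proves the claim.

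So $Z^{\xi_0}$ and $\bar Z^{\xi_0}$ solve the same equation $f(z,u)=\bar{\mathbf A}(z,u)f(q^\mu z,u)$. The matrix $\bar{\mathbf A}(0,u)$ is triangular, and its diagonal entries are monomials in $h$ and $u$, hence different from $q^{-k}$ for $k>0$. At $z=0$ both vectors equal the basis vector of the trivial coset, by Lemma \ref{limit}. They coincide by the argument of Lemma \ref{unique}. It remains to sum over the cosets.
\end{proof}

\section{The main theorem}

For $\sigma\in W_{K,J}$ we define the {\em normalized vertex function} of $\X_{K,J}$ as the restriction to $\LL$ of
\[
\VV_\sigma=\Gamma_\sigma(z)\prod_{\beta\in\Phi_J\cap\Phi_+}\phi(z^{\sigma\beta})\cdot\sigma^z\V_J(z,u;h),\qquad
\Gamma_\sigma(z)=\prod_{\beta\in\Phi_+\cap\sigma\Phi_-}\Gamma(z^\beta).
\]
The series $\sigma^z\V_J$ counts curves based at $\sigma P_J$. The slice enters only through the restriction of the equivariant variables, which reflects the fact that the moment map is constant on complete curves. The restriction exists by Propositions \ref{dual} and \ref{parab}. The prefactor stays finite and nonzero, as its roots lie outside $\Phi_K$. Let $\VV^\vee$ be defined in the same way for $G^\vee$, with $J\leftrightarrow K$, $z\leftrightarrow u$, $h\leftrightarrow h^\vee$. It is built from curves in $G^\vee/P^\vee_K$.

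\begin{theorem}\label{main}
For all $G$, all $J,K\subset I$ and all $\om\in W_{K,J}$, we have the identity of meromorphic functions on $\LL$
\[
\VV^\vee_{\om^{-1}}=\sum_{\sigma\in W_{K,J}}\frac{E_\sigma(X^J_\om)}{E_\sigma(X^J_\sigma)}\;\VV_\sigma .
\]
\end{theorem}

\begin{remark}\label{rem:inverse}\rm
For $J=K=\emptyset$ the theorem implies
\begin{equation}\label{inverse}
\sum_{\sigma}S^\vee_{\om'^{-1},\sigma^{-1}}\,S_{\sigma,\om}=\begin{cases}1&\om'=\om,\\0&\om'\ne\om.\end{cases}
\end{equation}
Indeed, let $k_{\om'}$ be the difference of the two sides. The theorem for $G$ and $G^\vee$ gives $\sum k_{\om'}\VV^\vee_{\om'^{-1}}=0$. By induction from \eqref{BS}, the shifts $z\mapsto q^\mu z$ and $u\mapsto q^\lambda u$ multiply $S_{\sigma,\om}$ by $u^{\sigma^{-1}\mu-\om^{-1}\mu}$ and $z^{\sigma\lambda-\om\lambda}$. So the first shift multiplies $k_{\om'}$ by $u^{\om'^{-1}\mu-\om^{-1}\mu}$. For regular dominant $\mu$ and general $u$ these factors have distinct absolute values, while each $\VV^\vee_{\om'^{-1}}$ is finite and nonzero at $z=0$. Iterating the shift shows that all $k_{\om'}$ vanish.
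\end{remark}

\begin{remark}\label{rem:RW}\rm
Identity \eqref{inverse} gives the main theorem of \cite{RW}, cf.\ \cite{LZZ}. For $J=K=\emptyset$ the proof below works with either $h$ or $h^\vee$ for $G^\vee$, and here we take $h$. Let $\tau_0$ be the longest element and
\begin{gather*}
\EE_\sigma(X_\om)=\prod_{\gamma>0,\ \om\gamma>0}\delta(u^{\gamma^\vee},h)\cdot E_\sigma(X_\om),\qquad
O_\sigma(\om)=\EE_{\tau_0\sigma}(X_{\tau_0\om})(\tau_0z,u^{-1}),\\
p_\sigma=\prod_{\beta>0}\delta(z^{\sigma\beta},h),\qquad p^\vee_\sigma=\prod_{\beta>0}\delta(u^{\sigma\beta^\vee},h),\qquad
\langle f,g\rangle=\sum_\sigma f_\sigma g_\sigma/p_\sigma .
\end{gather*}
The normalized recursion of \cite[\S4]{RW} reads $\EE(X_{\om s_i})=C_i(u_i^{-1})s_i^u\EE(X_\om)$ for all $\om$, where
\[
(C_i(\nu)f)_\sigma=\big(\delta(z^{\sigma\alpha_i},\nu)f_\sigma+\delta(z^{\sigma\alpha_i},h)f_{\sigma s_i}\big)/\delta(\nu,h).
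\]
Thus $C_i(\nu)C_i(\nu^{-1})=1$ and $O(\om s_i)=C_i(u_i)s_i^uO(\om)$. Since $C_i(\nu)$ is self-adjoint, reduction to $\om=\id$ shows that $\langle\EE(X_\om),O(\om')\rangle$ is $p^\vee_{\om^{-1}}$ for $\om'=\om$ and $0$ otherwise. Identity \eqref{inverse} is the same statement with $\EE_{\om'^{-1}}(X^\vee_{\sigma^{-1}})$ in place of $O_\sigma(\om')$, so these two functions are equal. Inverting all variables multiplies $\EE$ by $(-1)^{\ell(\tau_0)}$. Hence
\[
\EE_\sigma(X^\vee_\om)=(-1)^{\ell(\tau_0)}\,\EE_{\tau_0\om^{-1}}(X_{\tau_0\sigma^{-1}})\big((\tau_0z)^{-1},u,h^{-1}\big),
\]
which is the duality of \cite{RW}.
\end{remark}

\begin{proof}[Proof of Theorem \ref{main}]
We first keep all variables free. For $\sigma\in W$ put
\[
f_\sigma=\frac{\Gamma_\sigma(z)}{E_\sigma(X_\sigma)}\,\sigma^z\V=\prod_{\beta\in\Phi_+\cap\sigma\Phi_-}\frac{\phi(z^\beta)}{\phi(z^{-\beta})}\cdot\sigma^z\V .
\]
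Replacing $\sigma$ by $\sigma s_i$ multiplies the product by $\phi(z^{\sigma\alpha_i})/\phi(z^{-\sigma\alpha_i})$, for either sign of $\sigma\alpha_i$. Applying $\sigma^z$ to \eqref{three} therefore gives
\begin{equation}\label{f}
\Gamma(u_i)\,s_i^uf_\sigma=\delta(z^{\sigma\alpha_i},u_i^{-1})f_\sigma+\delta(z^{-\sigma\alpha_i},h)f_{\sigma s_i}.
\end{equation}
We claim that, with $\Gamma_{\om^{-1}}(u)$ formed from coroots,
\begin{equation}\label{borel}
\Gamma_{\om^{-1}}(u)\,(\om^{-1})^u\V=\sum_{\sigma\in W}E_\sigma(X_\om)f_\sigma .
\end{equation}
This is clear for $\om=\id$. Let $\om s_i>\om$ and apply $\Gamma(u_i)s_i^u$ to \eqref{borel}. The left side becomes the left side for $\om s_i$. By \eqref{f}, the coefficient of $f_\sigma$ on the right becomes the right side of \eqref{BS}. This proves \eqref{borel}.

Now restrict to $\LL$. All $f_\sigma$ are finite at its general point, by Proposition \ref{dual}. By \eqref{euler} and Proposition \ref{parab} for $G^\vee$, the left side of \eqref{borel} restricts to $\VV^\vee_{\om^{-1}}$.

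For $j\in J$ set $u_j=h$ in \eqref{f}, with $z$ still free. Since $\Gamma(h)=0$ and $\delta(a,h^{-1})=-\delta(a^{-1},h)$, we get $f_{\sigma s_j}=f_\sigma$. Thus on $\LL$ the function $f_\sigma$ depends only on $\sigma W_J$. If $s_k\sigma<\sigma$ for some $k\in K$, then $f_\sigma$ contains the factor $\phi(z_k)=\phi(h^\vee)=0$. So only the cosets of elements $\sigma\in W_{K,J}$ contribute. For these, $f_\sigma=\VV_\sigma/E_\sigma(X_\sigma)$ by Proposition \ref{parab}. By \eqref{push}, the coefficients over the coset add up to $E_\sigma(X^J_\om)$.
\end{proof}

\section{Kac--Moody flag varieties}

Let now $G$ be the Kac--Moody group of any generalized Cartan matrix, and $G^\vee$ the group of the transposed matrix. Roots are understood to be real. Define $E_\sigma(X_\om)$ by applying \eqref{BS} along a reduced word; this is the fixed point formula on a Bott--Samelson resolution of $X_\om$. Define $E_\sigma(X^J_\om)$ by the finite sum \eqref{push}, and $W_{K,J}$, $\LL$, $S$, $S^\vee$ as in Section \ref{sec:prelim}. There is no longest element in general, but \eqref{inverse} is still a finite sum.

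\begin{theorem}\label{KM}
For every generalized Cartan matrix, the classes $E_\sigma(X_\om)$ do not depend on the reduced word. For all $J,K\subset I$ and $\om,\om'\in W_{K,J}$, identity \eqref{inverse} holds, with $\sigma$ running over $W_{K,J}$.
\end{theorem}

\begin{proof}
We treat $\V$ as a symbol. Consider the vector space over the meromorphic functions on $(\CC^*)^I\times(\CC^*)^I$ with basis $\sigma^z\V$, $\sigma\in W$. The operators $w^z$ act on it semilinearly. Let $s_i^u$ be the semilinear operator that commutes with all $w^z$ and satisfies \eqref{three}. Using \eqref{three} twice, we find
\[
\Gamma(u_i)\Gamma(u_i^{-1})(s_i^u)^2\V=\big(\delta(z_i,u_i)\delta(z_i,u_i^{-1})+\Gamma(z_i)\Gamma(z_i^{-1})\big)\V .
\]
We have $\Gamma(x)\Gamma(x^{-1})=\delta(h,x)\delta(h,x^{-1})$, and the classical identity $\delta(a,b)\delta(a,b^{-1})=\wp(\log a)-\wp(\log b)$ gives $(s_i^u)^2=1$.

The proof of \eqref{borel} applies along any reduced word. If $s_is_j$ has finite order, the two reduced words for the longest element of $\langle s_i,s_j\rangle$ give the same right side, because they compute the same elliptic class for a semisimple group of rank two \cite{RW19}. So the $s_i^u$ satisfy the braid relations and define an action of $W$. Now \eqref{borel} holds for all $\om$ and shows independence of the word.

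Relation \eqref{three} is preserved by $z\leftrightarrow u$, $h\leftrightarrow h^\vee$. Hence the dual of \eqref{borel} holds as well, with dually defined vectors $f^\vee_{\om^{-1}}$. These two formulas express the bases $(f_\sigma)$ and $(f^\vee_{\om^{-1}})$ in terms of each other. Both transition matrices are triangular, and they restrict to $\LL$ with nonzero diagonal. We thus get a vector space with two bases over the meromorphic functions on $\LL$.

Let $j\in J$ and $\om s_j<\om$. At $u_j=h$, recursion \eqref{BS} gives $E_\sigma(X_\om)+E_{\sigma s_j}(X_\om)=0$. So $f^\vee_{\om^{-1}}$ is a nonzero multiple of $f_\om-f_{\om s_j}$, plus a combination of the $f_\sigma-f_{\sigma s_j}$ with $\sigma s_j<\sigma<\om$. Induction on length gives the first of the equalities below, and the second, for $k\in K$, is dual to it:
\begin{align*}
{\rm span}\{f_\sigma-f_{\sigma s_j}\}&={\rm span}\{f^\vee_{\om^{-1}}:\ \om s_j<\om\},\\
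{\rm span}\{f_\sigma:\ s_k\sigma<\sigma\}&={\rm span}\{f^\vee_{\om^{-1}}-f^\vee_{\om^{-1}s_k}\}.
\end{align*}
Take the quotient by the sum of all these subspaces. The left sides show that it has the basis $E_\sigma(X_\sigma)f_\sigma$, $\sigma\in W_{K,J}$. The right sides show that it has the basis $E_{\om^{-1}}(X^\vee_{\om^{-1}})f^\vee_{\om^{-1}}$, $\om\in W_{K,J}$. By \eqref{borel}, \eqref{push} and their duals, the transition matrices between these bases are $S$ and $S^\vee$. They are therefore mutually inverse.
\end{proof}

\section{Example: $\PP^3$ for $\Sp(2)$ and its mirror for $\SO(5)$}

Let $G=\Sp(2)$ with $\alpha_1$ short, $J=\{2\}$ and $K=\emptyset$. Then $\X_{K,J}=T^*\PP^3$. Its mirror is the resolved subregular slice of $\SO(5)$, a surface of type $A_3$. The fixed points are $\id,s_1,s_2s_1,s_1s_2s_1$. By Example \ref{proj}, the case $\om=\id$ of Theorem \ref{main} reads
\[
\V^{\SO(5)}\big((u_1,h),z;h^\vee\big)=\phi(z_2)\,\frac{(u_1/h)_\infty}{(qu_1)_\infty}\sum_{d\ge0}\frac{(qh,\,qhz_1,\,qhz_1z_2,\,qhz_1^2z_2)_d}{(q,\,qz_1,\,qz_1z_2,\,qz_1^2z_2)_d}\Big(\frac{u_1}h\Big)^d .
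\]
On the left $z_1,z_2$ record degrees of curves in the flag variety of $\SO(5)$. On the right they are torus weights on $\PP^3$.

The terms linear in $z$ can be checked directly. The based curves counted by $z_i$ form $\CC\times\CC^*$, with weights $q$ and $qu_i$. So the coefficient of $z_i$ on the left is
\[
\frac{(1-h)(1-qh)}{h(1-q)}\cdot\frac{qu_i}{1-qu_i}.
\]
For $i=2$ and $u_2=h$ this equals $q(1-h)/(1-q)$, the linear coefficient of $\phi(z_2)$. For $i=1$ the $q$-binomial theorem evaluates the coefficient on the right as $\frac{q(1-h)}{1-q}\big(1-\frac{1-u_1/h}{1-qu_1}\big)$, which is again the same.

For $\om=s_2s_1$ the Schubert variety is a plane. Formulas \eqref{BS} and \eqref{push}, simplified by Fay's identity, turn Theorem \ref{main} into
\[
\VV^\vee_{s_1s_2}=\delta(z_1,h)\,\delta\big(z_1z_2,\tfrac1{hu_1}\big)\,\VV_\id+\delta\big(z_2,\tfrac1{hu_1}\big)\,\VV_{s_1}+\VV_{s_2s_1}.
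\]

\begin{thebibliography}{AMSS}
\bibitem[AO]{AO} M. Aganagic, A. Okounkov, {\em Elliptic stable envelopes}, J. Amer. Math. Soc. 34 (2021), 79--133.
\bibitem[AMSS]{AMSS} P. Aluffi, L. Mihalcea, J. Sch\"urmann, C. Su, {\em Motivic Chern classes of Schubert cells, Hecke algebras, and applications to Casselman's problem}, Ann. Sci. \'Ec. Norm. Sup\'er. 57 (2024), 87--141.
\bibitem[BD]{BD} T. M. Botta, H. Dinkins, {\em Vertex functions for bow varieties and their mirror symmetry}, arXiv:2507.13219.
\bibitem[BR]{BR} T. M. Botta, R. Rim\'anyi, {\em Bow varieties: stable envelopes and their 3d mirror symmetry}, arXiv:2308.07300.
\bibitem[BSY]{BSY} J.-P. Brasselet, J. Sch\"urmann, S. Yokura, {\em Hirzebruch classes and motivic Chern classes for singular spaces}, J. Topol. Anal. 2 (2010), 1--55.
\bibitem[BFS]{BFS} A. Braverman, M. Finkelberg, J. Shiraishi, {\em Macdonald polynomials, Laumon spaces and perverse coherent sheaves}, arXiv:1206.3131.
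\bibitem[Ch]{Ch} O. Chalykh, {\em Macdonald polynomials and algebraic integrability}, Adv. Math. 166 (2002), 193--259.
\bibitem[Di]{Di} H. Dinkins, {\em 3d mirror symmetry of the cotangent bundle of the full flag variety}, arXiv:2011.08603.
\bibitem[FRW]{FRW} L. Feh\'er, R. Rim\'anyi, A. Weber, {\em Motivic Chern classes and K-theoretic stable envelopes}, arXiv:1802.01503.
\bibitem[GW]{GW} D. Gaiotto, E. Witten, {\em S-duality of boundary conditions in $\mathcal N=4$ super Yang--Mills theory}, Adv. Theor. Math. Phys. 13 (2009), 721--896.
\bibitem[GR]{GR} G. Gasper, M. Rahman, {\em Basic hypergeometric series}, 2nd ed., Cambridge Univ. Press, 2004.
\bibitem[KRW]{KRW} S. Kumar, R. Rim\'anyi, A. Weber, {\em Elliptic classes of Schubert varieties}, arXiv:1910.02313.
\bibitem[LZZ]{LZZ} C. Lenart, G. Zhao, C. Zhong, {\em Elliptic classes via the periodic Hecke module and its Langlands dual}, arXiv:2309.09140.
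\bibitem[vM]{vM} M. van Meer, {\em Bispectral quantum Knizhnik--Zamolodchikov equations for arbitrary root systems}, arXiv:0912.3784.
\bibitem[vMS]{vMS} M. van Meer, J. Stokman, {\em Double affine Hecke algebras and bispectral quantum Knizhnik--Zamolodchikov equations}, arXiv:0812.1005.
\bibitem[NS]{NS} M. Noumi, J. Shiraishi, {\em A direct approach to the bispectral problem for the Ruijsenaars--Macdonald $q$-difference operators}, arXiv:1206.5364.
\bibitem[O]{O} A. Okounkov, {\em Lectures on K-theoretic computations in enumerative geometry}, arXiv:1512.07363.
\bibitem[RSVZ]{RSVZ} R. Rim\'anyi, A. Smirnov, A. Varchenko, Z. Zhou, {\em Three-dimensional mirror self-symmetry of the cotangent bundle of the full flag variety}, SIGMA 15 (2019), 093.
\bibitem[RW19]{RW19} R. Rim\'anyi, A. Weber, {\em Elliptic classes of Schubert varieties via Bott--Samelson resolution}, arXiv:1904.10852.
\bibitem[RW]{RW} R. Rim\'anyi, A. Weber, {\em Elliptic classes on Langlands dual flag varieties}, arXiv:2007.08976.
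\bibitem[St]{St} J. Stokman, {\em Connection coefficients for basic Harish-Chandra series}, arXiv:1208.6145.
\end{thebibliography}

\end{document}
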